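\documentclass{amsart}
\usepackage{amssymb}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\X}{\mathcal{X}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\N}{\mathcal{N}}
\newcommand{\B}{\mathcal{B}}
\newcommand{\jx}{\langle x\rangle}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\erf}{erf}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\begin{document}

\title[3D quadratic NLS: critical scattering and blow-up]{3D quadratic NLS with electromagnetic potentials: critical scattering and small data blow-up}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
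We study the Schr\"odinger equation on $\R^3$ with electromagnetic potentials and a general quadratic nonlinearity. For combinations of $u^2$ and $\bar u^2$ we prove global existence and scattering for small data in the critical space $\dot H^{-1/2}$, with no weights. The potentials may be small and complex, or large and Hamiltonian with almost critical decay.

A term $|u|^2$ destroys this scattering theory. For the nonlinearity $|u|^2$ itself we show that every nonzero solution with data in $L^1\cap L^2$ blows up in finite time, and that the logarithm of the lifespan for data of size $\eps$ is comparable to $\eps^{-2}$. This settles the small data problem for $|u|^2$, which was open even without potentials.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Background}
The subject of this paper is the Cauchy problem on $[0,\infty)\times\R^3$
\begin{equation}\label{NLS}
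\begin{cases}
i\partial_tu+\Delta u=Lu+Q(u),\qquad u(0)=u_0,\\
Lu=a(x)\cdot\nabla u+V(x)u,\\
Q(u)=\lambda_1u^2+\lambda_2\bar u^2+\lambda_3|u|^2,
\end{cases}
\end{equation}
where $a$, $V$ and the $\lambda_j$ may be complex. It models the equations obtained by expanding a dispersive equation around a soliton. The main example of $H=-\Delta+L$ is the electromagnetic Hamiltonian
\begin{equation}\label{Ham}
H=-(\nabla-iA)^2+U,\qquad A,\ U\ \text{real}.
\end{equation}
The power $2$ is the Strauss exponent in three dimensions, so the form of $Q$ matters.

Suppose first that $\lambda_3=0$. For $L=0$, small localized solutions scatter by work of Hayashi and Naumkin \cite{HN} and of Germain, Masmoudi and Shatah \cite{GMS}. Germain, Hani and Walsh \cite{GHW} added an electric potential for $\bar u^2$. For $u^2$, L\'eger treated small electric potentials \cite{L1} and then small electromagnetic ones \cite{L2}, with data in $H^{10}$ and in a weighted space. Pusateri and Soffer \cite{PS} treated large electric potentials that are very smooth and decay rapidly, again with smooth weighted data. Recently Bejenaru, Borges and Chan \cite{BBC} reached the critical space $\dot H^{-1/2}$ when $L=0$, by means of trilinear restriction estimates.

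Much less is known when $\lambda_3\neq0$, even for $L=0$. Ginibre and Hayashi \cite{GH} proved almost global existence, and Wang \cite{W} proved global existence when $|u|^2$ is weakened at low frequencies. Ikeda and Inui \cite{II} proved blow-up for certain small data decaying more slowly than $|x|^{-2}$. Miyazaki and Sobajima \cite{MS} ruled out scattering for $|u|^q$ with $q$ strictly below the Strauss exponent. Whether small localized solutions for $|u|^2$ are global is listed as open in \cite{L2,PS,BBC}.

We prove the critical result for $\lambda_3=0$ with large electromagnetic potentials, and we answer the question about $|u|^2$ in the negative.

\subsection{Main results}

\subsubsection{Notations}
We write
\[
Lu=\nabla\cdot(au)+Wu,\quad W=V-\nabla\cdot a,\qquad
\D F(t)=-i\int_0^te^{i(t-s)\Delta}F(s)\,ds .
\]
Let $\widetilde{x_j}$ denote the two variables other than $x_j$, and set
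\[
\|b\|_{\M}=\sum_{j=1}^3\|b\|_{L^1_{x_j}L^\infty_{\widetilde{x_j}}}.
\]
A \emph{weight} is a function $\rho(x)\ge0$ with $\|\rho^2\|_\M\le1$. We define
\[
\|W\|_\N=\inf\{\|\sigma\|_{L^2}:\ |W|\le\sigma\rho\ \text{for some weight }\rho\},\qquad
\|u\|_E=\sup_{\rho}\|\rho u\|_{L^2_{t,x}} .
\]
The norms $\M$ and $\N$ are invariant under translations and under the natural scalings of $a$ and $W$. Moreover $\|W\|_\N^2\le\|W\|_{L^1}\|W\|_\M$. Since $cR^{-1/2}\mathbf 1_{|x|\le R}$ is a weight,
\begin{equation}\label{Morrey}
\int_0^\infty\!\!\int_{|x|\le R}|u|^2\,dx\,dt\lesssim R\,\|u\|_E^2 .
\end{equation}

For $N\in2^{\mathbb Z}$, $P_N$ is the Littlewood--Paley projection to $N/2\le|\xi|\le2N$. If the profile $f(t)=e^{-it\Delta}u(t)$ is right continuous in $L^2$, put
\[
\|u\|_{V^q}=\sup_t\|f(t)\|_{L^2}+\sup_{t_0<t_1<\cdots}\Big(\sum_j\|f(t_{j+1})-f(t_j)\|_{L^2}^q\Big)^{1/q}.
\]
We fix $p=11/5$ and define
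\[
\|u\|_{X^s}^2=\sum_NN^{2s}\|P_Nu\|_{V^p}^2,\qquad
\X=C([0,\infty);\dot H^{-1/2})\cap X^{-1/2}\cap E .
\]
Each dyadic piece of the profile of $u\in\X$ has a limit as $t\to\infty$. By dominated convergence there is $u_+\in\dot H^{-1/2}$ such that
\begin{equation}\label{scat}
\|u(t)-e^{it\Delta}u_+\|_{\dot H^{-1/2}}\to0\qquad\text{as }t\to\infty .
\end{equation}
Functions in $\X$ are locally square integrable, so \eqref{NLS} makes sense for them in distributions.

We consider two classes of potentials.
\begin{itemize}
\item[(A)] $\|a\|_\M+\|W\|_\N\le\delta_0$, where $\delta_0$ is a small absolute constant.
\item[(B)] $H$ has the form \eqref{Ham} with $A\in C^1$ and, for some $C_0$ and $0<\delta<1$,
\[
|A|+\jx(|\nabla A|+|U|)\le C_0\jx^{-1-\delta}.
\]
In addition $H\ge0$, and $Hv=0$ has no nonzero solution with $\jx^{-s}v\in L^2$ for all $s>1/2$.
\end{itemize}
In case (B) we have $a=2iA\in\M$ and $W=U+|A|^2-i\nabla\cdot A\in\N$, with no smallness.

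\subsubsection{Main theorems}

\begin{theorem}\label{T1}
Let $\lambda_3=0$ and assume {\rm(A)} or {\rm(B)}. There are $\eps_0,C>0$ such that, if $\|u_0\|_{\dot H^{-1/2}}\le\eps_0$, then \eqref{NLS} has a unique global solution with $\|u\|_\X\le C\eps_0$. It depends Lipschitz continuously on $u_0$, satisfies $\|u\|_\X\le C\|u_0\|_{\dot H^{-1/2}}$, and scatters in the sense of \eqref{scat}.

If $\partial^\alpha a\in\M$, $\partial^\alpha W\in\N$ and $\partial^\alpha u_0\in\dot H^{-1/2}$ for $|\alpha|\le m$, then $\partial^\alpha u\in\X$ for $|\alpha|\le m$.
\end{theorem}

The condition $\lambda_3=0$ cannot be dropped, whatever the potentials.

\begin{theorem}\label{T2}
Let $\lambda_3\ne0$, $a\in\M$ and $W\in\N$. No solution $u\in\X$ of \eqref{NLS} has $u_+\neq0$.
\end{theorem}

Under (B) the problem is locally well posed in $L^2$ (see Section \ref{known}). Let $T(u_0)$ be the forward lifespan. If it is finite, then $\|u(t)\|_{L^2}\to\infty$ as $t\to T(u_0)$.

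\begin{theorem}\label{T3}
Let $\lambda_3\neq0$ and $|\lambda_1|+|\lambda_2|\le c_*|\lambda_3|$, where $c_*>0$ is an absolute constant. Assume {\rm(B)} with $\delta>1/2$, and that either $A=0$ or $C_0$ is small in terms of $\delta$. In particular $L=0$, $Q(u)=|u|^2$ is allowed.
\begin{itemize}
\item[(i)] $T(u_0)<\infty$ for every nonzero $u_0\in L^1\cap L^2$.
\item[(ii)] If $0\neq\phi\in L^2\cap\dot H^{-1/2}$, then $T(\eps\phi)\le\exp(C\eps^{-2})$ for small $\eps>0$.
\item[(iii)] If $A=0$ and $\phi\in L^1\cap H^1$, then $T(\eps\phi)\ge\exp(c\eps^{-2})$ for small $\eps>0$.
\end{itemize}
The constants $c,C>0$ depend on $\phi$ and on the equation.
\end{theorem}

\begin{remark}
The hypotheses of the main theorem of \cite{L2} imply those of Theorem \ref{T1}, after a time translation. Indeed, the norm used there for the potentials controls $L^1$ and $\M$, and it is assumed small on $(1-\Delta)^5a$ and $(1-\Delta)^5V$. This gives (A). The weighted norm on the data controls the low frequencies in $\dot H^{-1/2}$, by Poincar\'e's inequality in $\xi$.

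Our solutions approach free waves, whereas the scattering statement of \cite{L2} involves a correcting operator. On the other hand, the weighted bounds and decay rates of \cite{L2,PS} need localized data, and we do not reprove them. The case $L=0$ of Theorem \ref{T1} is due to \cite{BBC}.
\end{remark}

\begin{remark}
Some restriction on $\lambda_1,\lambda_2$ is necessary in Theorem \ref{T3}. For example $u^2+|u|^2=2u\re u$ conserves the $L^2$ norm, so all its $L^2$ solutions are global. We do not determine the optimal $c_*$, and we do not prove blow-up for large magnetic potentials.
\end{remark}

\subsection{Set-up and general idea of the proof}

\subsubsection{The potentials}
At regularity $-1/2$, local smoothing controls $u$ itself in $L^2_{t,x}$, and it recovers the derivative in $\nabla\cdot(au)$. The operator $I-\D L$ can therefore be inverted on $E$ by Kato's theory of smooth perturbations \cite{K}. A space combining bounded variation with local smoothing also appears in \cite{Be}. To sum the dyadic pieces of $\D Lu$ we use variation of order $p>2$, so the nonlinear estimate must hold in this larger space.

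\subsubsection{The resonances}
The estimate of \cite{BBC} is in $V^2$. We give a different proof, which reaches $V^p$ and uses no restriction theorem. We show that the contributions to $\int e^{-it\Delta}(u_1u_2)\,dt$ from two time intervals at distance $T$ have inner product $O(T^{-1/2+})$. To do so we pair $u_1$ at one time with $u_2$ at the other, as one pairs tubes in bilinear restriction theory \cite{T}. The resulting operator is diagonalized by the Mellin transform.

\subsubsection{Blow-up}
Let $m(R)=R^{-1}\int_0^{R^2}\!\int_{|x|\le R}|u|^2$. The test function method gives $m(R)\lesssim1$, and the outgoing wave gives $m(R)\gtrsim\eps^2$. Bounds of this type contradict each other below the Strauss exponent \cite{MS}, but here they are compatible.

We gain a logarithm by testing against the free evolution of $1/|x|$, whose real part is positive. This gives, up to lower order terms,
\[
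\sum_{k<n}m(2^k)\lesssim\sqrt{n\,m(2^n)},
\]
a Riccati inequality that fails once $n\gg\eps^{-2}$. The use of a positive self-similar solution of the adjoint equation is inspired by the treatment of the critical wave equation in \cite{Z,ISW}.

\subsection{Organization of the paper}
Section \ref{S2} contains the linear theory and Section \ref{S3} the trilinear estimate. Theorem \ref{T1} is proved in Section \ref{S4}. Theorems \ref{T2} and \ref{T3} are proved in Section \ref{S5}; the proof of Theorem \ref{T3} is independent of Sections \ref{S3} and \ref{S4}. Three technical lemmas are placed in the appendix.

\section{Smoothing and Strichartz estimates}\label{S2}

\subsection{Known results}\label{known}
We use the Strichartz estimates $\|e^{it\Delta}f\|_{L^q_tL^r_x}\lesssim\|f\|_{L^2}$ for $2/q+3/r=3/2$, $q>2$. We also use the smoothing estimates of Kenig, Ponce and Vega \cite{KPV}:
\begin{equation}\label{KPV}
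\begin{split}
\||\partial_j|^{1/2}e^{it\Delta}f\|_{L^\infty_{x_j}L^2_{t,\widetilde{x_j}}}&\lesssim\|f\|_{L^2},\\
\|\partial_j\D F\|_{L^\infty_{x_j}L^2_{t,\widetilde{x_j}}}&\lesssim\|F\|_{L^1_{x_j}L^2_{t,\widetilde{x_j}}}.
\end{split}
\end{equation}
If the supports of $\hat f$ and $\hat g$ are at distance $\gtrsim N$ and one of them has diameter $\lesssim K$, then Bourgain's bilinear estimate \cite{Bo} reads
\begin{equation}\label{bil}
\|e^{it\Delta}f\,e^{it\Delta}g\|_{L^2_{t,x}}\lesssim KN^{-1/2}\|f\|_{L^2}\|g\|_{L^2}.
\end{equation}

For large potentials, smoothing and Strichartz estimates go back to \cite{EGS}. We use the following consequence of D'Ancona's results \cite[Theorems 1.1 and 1.3]{DA}.

\begin{lemma}\label{DA}
Assume {\rm(B)}, and let $\rho_0=\jx^{-(1+\delta)/2}$ and $R(z)=(H-z)^{-1}$. Then $\rho_0\nabla R(z)\rho_0$ and $\jx^{-1}\rho_0R(z)\rho_0$ are bounded on $L^2$, uniformly for $0<|\im z|\le1$. The group $e^{-itH}$ satisfies the Strichartz estimates.
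\end{lemma}

By the Phragm\'en--Lindel\"of principle, the resolvent bounds extend to all nonreal $z$. They show that $H$ has no eigenvalues. Short range scattering theory \cite[Chapter XIV]{Ho} then gives, for each $\phi\in L^2$,
\begin{equation}\label{AC}
e^{-it\Delta}e^{-itH}\phi\to\phi_+\ \text{ in }L^2,\qquad\|\phi_+\|_{L^2}=\|\phi\|_{L^2}.
\end{equation}

We have $\|Q(u)\|_{L^{4/3}_tL^{3/2}_x}\lesssim T^{1/4}\|u\|_{L^4_tL^3_x}^2$ on an interval of length $T$. So under (B) the usual contraction gives a unique local solution in $C_tL^2\cap L^4_tL^3_x$, in both time directions. For $|t|\le c\|u_0\|_{L^2}^{-4}$ it satisfies
\begin{equation}\label{LWP}
\|u(t)\|_{L^2}\le2\|u_0\|_{L^2},\qquad\|u(t)-e^{-itH}u_0\|_{L^2}\lesssim|t|^{1/4}\|u_0\|_{L^2}^2 .
\end{equation}

\subsection{Basic lemmas for the potential part}

\begin{lemma}\label{smo}
Let $\rho,\rho'$ be weights and let $\|\sigma\|_{L^2}\le1$. Then
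\begin{gather}
\|\rho e^{it\Delta}f\|_{L^2_{t,x}}\lesssim\|f\|_{\dot H^{-1/2}},\qquad
\|\sigma e^{it\Delta}f\|_{L^2_{t,x}}\lesssim\|f\|_{\dot H^{1/2}},\label{hom}\\
\|\rho\,\D\partial_j(\rho'G)\|_{L^2_{t,x}}+\|\rho\,\D(\sigma G)\|_{L^2_{t,x}}\lesssim\|G\|_{L^2_{t,x}}.\label{inhom}
\end{gather}
\end{lemma}

\begin{proof}
For the first bound in \eqref{hom}, split $f$ according to the largest coordinate $|\xi_j|$ and use \eqref{KPV}. For the second, Plancherel's theorem in $t$ and polar coordinates in $\xi$ give $\|e^{it\Delta}f\|_{L^\infty_xL^2_t}\lesssim\|f\|_{\dot H^{1/2}}$.

The first term of \eqref{inhom} is bounded by \eqref{KPV}. For the second, the Laplace transform $\int_0^\infty e^{izt}(\cdot)\,dt$, $\im z>0$, turns $\D$ into $-R_0(z)$, where $R_0(z)=(-\Delta-z)^{-1}$. The kernel of $R_0(z)$ is bounded by $|x-y|^{-1}$. Splitting according to the largest coordinate of $x-y$, we find
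\[
\int\rho(x)^2|x-y|^{-2}dx\lesssim\|\rho^2\|_\M .
\]
So the Hilbert--Schmidt norm of $\rho R_0(z)\sigma$ is bounded uniformly in $z$.
\end{proof}

The next lemma is where $p>2$ is used.

\begin{lemma}\label{Gamma}
With $\rho,\sigma$ as above, let $(\Gamma,s)$ be one of $(\rho,\frac12)$, $(\rho\partial_j,-\frac12)$, $(\sigma,-\frac12)$. For $G\in L^2(\R\times\R^3)$, the function
\[
v(t)=\int_{-\infty}^te^{i(t-t')\Delta}\Gamma^*G(t')\,dt'
\]
is continuous in $\dot H^s$, and $\|v\|_{X^s}\lesssim\|G\|_{L^2}$. The same holds with $\int_t^\infty$.
\end{lemma}

\begin{proof}
The dual of \eqref{hom} is
\begin{equation}\label{dual}
\Big\|\int_Ie^{-it\Delta}\Gamma^*G\,dt\Big\|_{\dot H^s}\lesssim\|G\|_{L^2(I\times\R^3)}.
\end{equation}
This gives the continuity and the bound $N^s\|P_Nv\|_{V^2}\lesssim\|G\|_{L^2}$.

Choose a Schwartz function $h$ with $\int e^{it\tau}h(t)\,dt=1$ for $\tau\in[\frac14,4]$. Applying \eqref{dual} to $N^2h(N^2t)g(x)$, we obtain $\|P_N\Gamma^*g\|_{\dot H^s}\lesssim N\|g\|_{L^2}$.

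Now write $G=\sum_KG_K$, where $G_K$ has time frequencies $K^2\le|\tau|<4K^2$, and let $v_K$ be the corresponding part of $v$. Suppose $K\ge8N$ or $K\le N/8$. Then $P_Nv_K$ is obtained from $P_N\Gamma^*G_K$ by dividing the space-time Fourier transform by $i(\tau+|\xi|^2)$, which has size $\max(K,N)^2$. By Cauchy--Schwarz in $\tau$,
\[
N^s\|P_Nv_K\|_{L^\infty_tL^2_x}\lesssim\frac{NK}{\max(K,N)^2}\|G_K\|_{L^2}.
\]
Since $\|\cdot\|_{V^p}\lesssim\|\cdot\|_{V^2}^{2/p}\|\cdot\|_{L^\infty_tL^2_x}^{1-2/p}$, we get for all $K$ and $N$
\[
N^s\|P_Nv_K\|_{V^p}\lesssim\min(K/N,N/K)^{1-2/p}\|G_K\|_{L^2}.
\]
We conclude by Young's inequality and the orthogonality of the $G_K$.
\end{proof}

\begin{proposition}\label{lin}
We have $\|e^{it\Delta}f\|_\X\lesssim\|f\|_{\dot H^{-1/2}}$ and
\begin{equation}\label{DL}
\|\D Lu\|_\X\lesssim(\|a\|_\M+\|W\|_\N)\|u\|_E .
\end{equation}
Under {\rm(A)} or {\rm(B)}, the operator $I-\D L$ is invertible on $\X$.
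\end{proposition}

\begin{proof}
The first bound follows from \eqref{hom}. For the second, write $|a|=\|a\|_\M\,\rho^2$ and $|W|\le\sigma\rho'$ with weights $\rho,\rho'$. Then $Lu=\sum_j\partial_j(\rho G_j)+\sigma G$, where $|G_j|\le\|a\|_\M\,\rho|u|$ and $|G|\le\rho'|u|$. So \eqref{DL} follows from \eqref{inhom} and Lemma \ref{Gamma}. Under (A) we invert by a Neumann series.

Under (B), factor $L=Y^*Z$ with
\[
Z=\rho_0,\qquad Y^*G=\nabla\cdot(a\rho_0^{-1}G)+W\rho_0^{-1}G .
\]
Here $\rho_0$ is a multiple of a weight, $|a|\rho_0^{-1}\lesssim\rho_0$, and $|W|\rho_0^{-1}\lesssim\jx^{-1}\rho_0\in L^2$. Hence $Z:\X\to L^2_{t,x}$ and $\D Y^*:L^2_{t,x}\to\X$ are bounded.

The Laplace transform turns $I-Z\D Y^*$ into multiplication by $I+ZR_0(z)Y^*$ on the $L^2_x$-valued Hardy space of the upper half-plane. By the resolvent identity, this function has the inverse $I-ZR(z)Y^*$. The latter is analytic, and it is bounded by Lemma \ref{DA}, since $|Yv|\lesssim\rho_0(|\nabla v|+\jx^{-1}|v|)$. Thus $I-Z\D Y^*$ is invertible on $L^2_{t,x}$, and
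\[
(I-\D L)^{-1}=I+\D Y^*(I-Z\D Y^*)^{-1}Z .\qedhere
\]
\end{proof}

\section{The trilinear estimate}\label{S3}

In this section we estimate
\[
\Lambda^+(u_1,u_2,u_3)=\iint u_1u_2\bar u_3\,dx\,dt,\qquad\Lambda^-(u_1,u_2,u_3)=\iint u_1u_2u_3\,dx\,dt .
\]
An \emph{$M$-step wave at frequency $N$} is a function $\sum_{n=1}^M\mathbf 1_{I_n}(t)e^{it\Delta}f_n$. Here the $I_n$ are disjoint bounded intervals, $\|f_n\|_{L^2}\le1$, and $\hat f_n$ is supported in $N/2\le|\xi|\le2N$.

\begin{proposition}\label{tri}
Let $u_i$ be $M_i$-step waves at frequencies $N_i$. Put $K=\min N_i$, $N=\max N_i$ and $M=M_1M_2M_3$. Then
\[
|\Lambda^\pm(u_1,u_2,u_3)|\lesssim\Big(\frac{N_3}{N_1N_2}\Big)^{1/2}\Big(\frac KN\Big)^{1/24}M^{9/20}.
\]
\end{proposition}

We first record the consequence that we need.

\begin{corollary}\label{triX}
If $u_3$ vanishes outside a bounded time interval, then
\[
\sum_{N_1,N_2,N_3}|\Lambda^\pm(P_{N_1}u_1,P_{N_2}u_2,P_{N_3}u_3)|\lesssim\|u_1\|_{X^{-1/2}}\|u_2\|_{X^{-1/2}}\|u_3\|_{X^{1/2}}.
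\]
\end{corollary}

\begin{proof}
We use the decomposition of Koch and Tataru (see \cite{HHK}). Let $\|u\|_{V^p}\le1$ on a bounded interval. Stop each time the profile has moved by $2^{-k}$ since the last stop. This gives a step function with $O(2^{pk})$ steps that is uniformly within $2^{-k}$ of the profile. By telescoping, $u$ is a constant times $\sum_{k\ge0}2^{-k}u^{(k)}$, where $u^{(k)}$ is an $O(2^{pk})$-step wave.

Since $9p/20<1$, Proposition \ref{tri} remains true with $M^{9/20}$ replaced by the product of the three $V^p$ norms. The form vanishes unless the two largest frequencies are comparable. The factor $(K/N)^{1/24}$ then allows us to sum by Cauchy--Schwarz.
\end{proof}

\subsection{High modulations}\label{high}
Fix a Schwartz function $\varphi$ on $\R$ with integral $1$ and Fourier support in $[-1,1]$. For $\ell>0$, let $S=S_\ell$ convolve the profile in time with $\ell\varphi(\ell\,\cdot)$. If $u$ is an $M$-step wave, then $Su$ is an average of $M$-step waves with the same $f_n$.

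Summing over the steps, we see that $u$ and $Su$ have $L^q_tL^r_x$ norm $O(M^{1/q})$ for each Strichartz pair. Likewise \eqref{bil} holds for two such functions, with $\|f\|_{L^2}$ replaced by $(\sum_n\|f_n\|_{L^2}^2)^{1/2}$ and similarly for $g$. The profile of $u$ differs from its translate by $h$ on a set of measure $O(M|h|)$, so
\begin{equation}\label{mod}
\|(1-S)u\|_{L^q_tL^2_x}\lesssim(M/\ell)^{1/q},\qquad1\le q<\infty .
\end{equation}

Write
\[
\Lambda^\pm(u_1,u_2,u_3)=\Lambda^\pm(Su_1,Su_2,Su_3)+\mathcal R_1+\mathcal R_2+\mathcal R_3 .
\]
In $\mathcal R_i$ the factor $u_i$ is replaced by $(1-S)u_i$, and $u_j$ by $Su_j$ for $j<i$. Place $(1-S)u_i$ in $L^{5/2}_tL^2_x$ and the other two factors in $L^{10/3}_{t,x}$. Applying Bernstein's inequality to the factor of lowest frequency, we get
\begin{equation}\label{R}
|\mathcal R_i|\lesssim\ell^{-2/5}K^{3/10}M^{2/5}.
\end{equation}

\smallskip
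\noindent\underline{Case 1: the form is $\Lambda^-$, or it is $\Lambda^+$ and $N_3\le N/8$.}
The phase $|\xi_1|^2+|\xi_2|^2\pm|\xi_3|^2$ is $\gtrsim N^2$. For $\ell=cN^2$ with $c$ small, only the $\mathcal R_i$ remain. If $K\sim N$, then \eqref{R} suffices.

If $K\ll N$, place $(1-S)u_i$ in $L^2_{t,x}$ and apply \eqref{bil} to the other two factors. When both of these have high frequency, their frequencies are opposite up to $O(K)$. We then cut them into frequency cubes of side $K$ and sum by Cauchy--Schwarz. In all cases $|\mathcal R_i|\lesssim KN^{-3/2}M^{1/2}$. The geometric mean with \eqref{R} is
\[
K^{1/2}N^{-1}(K/N)^{3/20}M^{9/20},
\]
which suffices because $K^{1/2}N^{-1}\le(N_3/N_1N_2)^{1/2}$.

\smallskip
\noindent\underline{Case 2: the form is $\Lambda^+$ and $N_3\ge N/4$.}
By symmetry and scaling we assume $1=N_1\le N_2$. Then $N_2\sim N_3$, and from now on we write $N$ for $N_2$. We must prove the bound $N^{-1/24}M^{9/20}$. Take $\ell=c_0:=2^{-14}$.

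By \eqref{R}, $|\mathcal R_i|\lesssim M^{2/5}$. For large $N$ we also have $|\mathcal R_i|\lesssim N^{-1/2}M$. For $i=2,3$ this follows from \eqref{mod} with $q=2$ and \eqref{bil}. For $i=1$, write $(1-S)u_1=\sum_n\psi_n(t)e^{it\Delta}f_n$ with $\|\psi_n\|_{L^2}\lesssim1$. Then
\[
|\mathcal R_1|\le\sum_n\|\psi_n\|_{L^2}\|u_2\,e^{it\Delta}f_n\|_{L^2_{t,x}}\|u_3\|_{L^\infty_tL^2_x}\lesssim N^{-1/2}M_1M_2^{1/2}.
\]
The geometric mean with weights $\frac{11}{12},\frac1{12}$ gives the required bound. It remains to treat $\Lambda^+(Su_1,Su_2,Su_3)$.

\subsection{The resonant kernel}
Let $\Omega$ be the set of $(\kappa,\xi)\in\R^6$ for which $\eta=\xi-\kappa$ satisfies
\[
\tfrac12\le|\xi|\le2,\qquad\tfrac N2\le|\eta|\le2N,\qquad|\xi\cdot\eta|\le7c_0 .
\]
For $G,G'\in L^2(\Omega)$ define
\[
\mathcal K_{t,t'}(G,G')=\int e^{2i[(t-t')\xi\cdot\xi'-t\,\xi\cdot\kappa+t'\xi'\cdot\kappa]}\,G(\kappa,\xi)\overline{G'(\kappa,\xi')}\,d\xi\,d\xi'd\kappa .
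\]
For distinct dyadic intervals of the same length $T$, we write $J\sim J'$ if they are not adjacent but their parents are. In that case $T\le|t-t'|\le4T$ on $J\times J'$.

\begin{lemma}\label{key}
Let $T\ge1/c_0$ be dyadic. There are Hilbert norms $\|\cdot\|_J$ on $L^2(\Omega)$, indexed by the dyadic intervals of length $T$, such that
\[
\sum_J\|G\|_J^2\lesssim\|G\|_{L^2}^2
\]
and the following holds. Let $J\sim J'$, let $I\subset J$ and $I'\subset J'$ be intervals, and let $|\mu|,|\mu'|\le4c_0$. Let $b,b'$ have supremum and total variation $O(1)$ on $I,I'$. Then
\[
\Big|\int_I\!\int_{I'}b(t)b'(t')e^{i(\mu t-\mu't')}\mathcal K_{t,t'}(G,G')\,dt'dt\Big|\lesssim\frac{\log T}{N\sqrt T}\,\|G\|_J\|G'\|_J .
\]
\end{lemma}

\begin{proof}
\underline{Step 1: coordinates.} Fix $\kappa$ and put $k=|\kappa|$ and $y=\xi\cdot\kappa$. Let $\xi_\perp\in\R^2$ be the component of $\xi$ orthogonal to $\kappa$, so that $d\xi=k^{-1}d\xi_\perp dy$. On $\Omega$ we have $k\sim N$, $y=|\xi|^2-\xi\cdot\eta$ and $k^2-y=|\eta|^2-\xi\cdot\eta$. Hence $\frac15\le y\le\min(5,k^2-\frac15)$.

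Insert factors $\chi(y)\chi(y')$, where $\chi=1$ on this interval, $|\chi|+|\chi'|\lesssim1$, and $\chi$ is supported in $\frac16\le y\le\min(6,k^2-\frac16)$. With $s=t-t'$, the full phase is
\[
2\big[s\,\xi_\perp\cdot\xi_\perp'+tc-t'c'\big],\qquad c=\frac{yy'}{k^2}-y+\frac\mu2,\quad c'=\frac{yy'}{k^2}-y'+\frac{\mu'}2 .
\]
On the support of the cutoffs $y(1-y'/k^2)\ge1/222$, and symmetrically. Therefore $|c|,|c'|\gtrsim1$.

\smallskip
\underline{Step 2: the variables $\xi_\perp,\xi'_\perp$.} Let $w$ be bounded, with compact support in $(0,\infty)$ or in $(-\infty,0)$. The operator on $L^2(\R^2)$ with kernel $\int w(s)e^{2is\xi_\perp\cdot\xi_\perp'}ds$ has norm
\[
\lesssim\sup_{\theta\in\R}\Big|\int w(s)|s|^{-1+i\theta}ds\Big| .
\]
Indeed, up to a fixed rescaling it is the Fourier transform followed by $\int w(s)|s|^{-1}U_{|s|}\,ds$, where $U_sg(x)=s\,g(sx)$. The $U_s$ form a unitary representation of $(0,\infty)$, so the spectral theorem gives the claim.

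For fixed $y,y'$, our operator in $\xi_\perp,\xi'_\perp$ thus has norm $\lesssim\sup_\theta|K_\theta|$, where
\[
K_\theta=\int_I\!\int_{I'}b(t)b'(t')\,|t-t'|^{-1+i\theta}e^{2i(tc-t'c')}\,dt'dt .
\]

\smallskip
\underline{Step 3: the variables $y,y'$.} We claim that
\begin{equation}\label{Kth}
|K_\theta|\lesssim T^{-1/2}\min\big(T,|c-c'|^{-1}\big).
\end{equation}
Functions of bounded variation are averages of indicator functions of intervals, so we may assume $b=b'=1$. On any interval contained in $\{T\le|s|\le4T\}$,
\begin{equation}\label{vdC}
\Big|\int|s|^{-1+i\theta}e^{2ics}ds\Big|\lesssim T^{-1/2}\qquad\text{if }|c|\gtrsim1 .
\end{equation}
This is van der Corput's lemma, with the first derivative if $|\theta|\le|c|T$ and the second otherwise. Integrating first in $t$, we get $|K_\theta|\lesssim T^{1/2}$.

Alternatively, write $tc-t'c'=sc+t'(c-c')$ and integrate first in $t'\in I'\cap(I-s)$. This produces $(2i(c-c'))^{-1}$ times two endpoint terms. Each endpoint is a constant, or a constant minus $s$, on each of at most two intervals of $s$. The remaining integrals are of the form \eqref{vdC}, with frequency $c$ or $c'$. This proves \eqref{Kth}.

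Now $c-c'=y'-y+(\mu-\mu')/2$, and $y,y'$ are bounded. By Schur's test, the form at fixed $\kappa$ has norm $\lesssim k^{-1}T^{-1/2}\log T$ on $L^2(d\xi)$. This bound uses only the cutoffs $\chi$, and not the supports of $G$ and $G'$.

\smallskip
\underline{Step 4: orthogonality in $J$.} Let $t_J$ be the left endpoint of $J$. Translate $t$ and $t'$ by $t_J$, so that $|t|,|t'|\le4T$. Up to a unimodular constant, this multiplies $G$ by $e^{-2it_Jy}$ and $G'$ by $e^{-2it_Jy'}$. Define
\[
G^\sharp=(1-T^{-1}\partial_y)^{-1}\big(e^{-2it_Jy}G\big),\qquad\|G\|_J=\|G^\sharp\|_{L^2(d\kappa\,d\xi)} .
\]
Since $t_J$ runs over $T\mathbb Z$, Plancherel's theorem in $y$ gives $\sum_J\|G\|_J^2\lesssim\|G\|_{L^2}^2$.

After integration by parts, the form acts on $G^\sharp$ and $G'^\sharp$, and $(1+T^{-1}\partial_y)(1+T^{-1}\partial_{y'})$ falls on the kernel. This only multiplies the exponential by a polynomial in $t/T$ and $t'/T$ of degree at most two. Its coefficients are bounded functions of $(y,y')$ supported in $\operatorname{supp}\chi\times\operatorname{supp}\chi$. Steps 2 and 3 apply to each monomial. We finish by Cauchy--Schwarz in $\kappa$.
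\end{proof}

\subsection{Low modulations}
We now complete Case 2, and with it the proof of Proposition \ref{tri}.

In $\Lambda^+(Su_1,Su_2,Su_3)$, the frequencies $\xi$ of $u_1$ and $\eta$ of $u_2$ satisfy $|2\xi\cdot\eta|\le3c_0$. Tile frequency space by cubes $C$ of side $c_0$, with centers $\eta_C$ and sharp projections $P_C$. For $\eta\in C$ we then have $|\xi\cdot\eta_C|\le4c_0$.

Let $\Pi_C$ be the multiplier $\chi_1(\xi\cdot\eta_C/c_0)$, where $0\le\chi_1\le1$ is smooth, equal to $1$ on $[-4,4]$ and supported in $[-5,5]$. It is bounded on $L^4$ uniformly in $C$. Put
\[
F_C(t)=e^{-it\Delta}\big(\Pi_CSu_1\cdot P_CSu_2\big),\qquad\mathbf F=(F_C)_C\in\ell^2L^2_x .
\]
The two factors in $F_C$ have frequencies with $|\xi\cdot\eta|\le7c_0$, and hence $|\xi-\eta|\sim N$. The $F_C$ have boundedly overlapping Fourier supports, and $Su_3$ is an average of $M_3$-step waves. So it suffices to prove that, for any $M_3$ disjoint bounded intervals $I_j$,
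\begin{equation}\label{goal}
\sum_j\Big\|\int_{I_j}\mathbf F\,dt\Big\|\lesssim N^{-3/10}M^{9/20}.
\end{equation}
By \eqref{bil}, and by the $L^{8/3}_tL^4_x$ Strichartz estimate with Minkowski's inequality in $C$,
\begin{equation}\label{F}
\|\mathbf F\|_{L^2_t}\lesssim N^{-1/2}(M_1M_2)^{1/2},\qquad\|\mathbf F\|_{L^{4/3}_t}\lesssim(M_1M_2)^{3/8}.
\end{equation}

Use the Whitney decomposition of the $(t,t')$ plane into the squares $J\times J'$, with $J\sim J'$ of length $T\ge1/c_0$, and a remaining region in $|t-t'|\le2/c_0$. It gives
\[
\Big\|\int_{I_j}\mathbf F\,dt\Big\|^2=\beta_{j,1}+\sum_{T\ge1/c_0}\beta_{j,T},
\]
where $\beta_{j,1}$ comes from the remaining region and
\[
\beta_{j,T}=\sum_{\substack{J\sim J'\\|J|=T}}\int_{J\cap I_j}\int_{J'\cap I_j}\langle\mathbf F(t),\mathbf F(t')\rangle\,dt'dt .
\]
We bound these terms in two ways, for all $T$ including $T=1$.

\smallskip
\noindent\underline{First bound.} Young's inequality gives $|\beta_{j,T}|\lesssim T^{1/2}\|\mathbf F\|_{L^{4/3}(I_j)}^2$. By H\"older's inequality in $j$ and \eqref{F},
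\begin{equation}\label{b1}
\sum_j|\beta_{j,T}|^{1/2}\lesssim T^{1/4}M^{3/8}.
\end{equation}

\smallskip
\noindent\underline{Second bound.} We claim that
\begin{equation}\label{b2}
\sum_j|\beta_{j,T}|\lesssim N^{-1}T^{-1/2}(\log2T)^5M_1M_2 .
\end{equation}
For $T=1$ this follows from \eqref{F}. Let $T\ge1/c_0$ and fix $C$. Denote by $g_1(t)$ and $g_2(t)$ the profiles of $\Pi_CSu_1$ and $P_CSu_2$. Put $[f,g](\kappa,\xi)=\hat f(\xi)\overline{\hat g(\xi-\kappa)}$. Up to a constant,
\[
\widehat{F_C}(t,\zeta)=\int e^{2it\,\xi\cdot(\zeta-\xi)}\hat g_1(t,\xi)\hat g_2(t,\zeta-\xi)\,d\xi .
\]
The substitution $\kappa=\xi+\xi'-\zeta$ therefore gives, up to a constant,
\begin{equation}\label{swap}
\langle F_C(t),F_C(t')\rangle=\mathcal K_{t,t'}\big([g_1(t),g_2(t')],\,[g_1(t'),g_2(t)]\big).
\end{equation}
Both arguments are supported in $\Omega$.

We have $g_i(t)=\sum_n\varphi_{i,n}(t)g_{i,n}$, where the $\varphi_{i,n}$ are the smoothed indicator functions of the steps of $u_i$. Fix a real Schwartz function $\omega$ with Fourier support in $[-1,1]$ and $\omega\ge1$ on $[-4,4]$. Put $\omega_J(t)=\omega((t-t_J)/T)$ and write
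\[
\omega_J(t)\varphi_{i,n}(t)=\int h_{i,n}(\mu)e^{i\mu t}d\mu .
\]
The $h_{i,n}$ are supported in $[-2c_0,2c_0]$. Then
\begin{gather*}
\omega_J(t)\omega_J(t')[g_1(t),g_2(t')]=\iint e^{i(\mu_1t-\mu_2t')}G_{\mu_1,\mu_2}\,d\mu_1d\mu_2,\\
G_{\mu_1,\mu_2}=\sum_{n,n'}h_{1,n}(\mu_1)\overline{h_{2,n'}(\mu_2)}\,[g_{1,n},g_{2,n'}].
\end{gather*}
Apply Lemma \ref{wiener} in each variable, and then Cauchy--Schwarz. This gives
\[
\iint\|G_{\mu_1,\mu_2}\|_J\,d\mu_1d\mu_2\lesssim(\log T)^2\Big(\sum_{n,n'}\|[g_{1,n},g_{2,n'}]\|_J^2\Big)^{1/2}.
\]
Insert this representation in both arguments of \eqref{swap}, and use Lemma \ref{key} with $b=b'=\omega_J^{-2}$. For all intervals $I\subset J$ and $I'\subset J'$ we obtain
\[
\Big|\int_I\!\int_{I'}\langle F_C(t),F_C(t')\rangle\,dt'dt\Big|\lesssim\frac{(\log T)^5}{N\sqrt T}\sum_{n,n'}\|[g_{1,n},g_{2,n'}]\|_J^2 .
\]
For given $J\sim J'$, at most one $I_j$ meets both, because it must contain the gap between them. Summing over $J\sim J'$ turns the last sum into $O(\sum_{n,n'}\|g_{1,n}\|_{L^2}^2\|g_{2,n'}\|_{L^2}^2)$. Summing over $C$ then gives $O(M_1M_2)$. This proves \eqref{b2}.

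\smallskip
By \eqref{b2} and Cauchy--Schwarz in $j$, we have $\sum_j|\beta_{j,T}|^{1/2}\lesssim N^{-1/2}T^{-1/5}M^{1/2}$. Take the geometric mean of this bound and \eqref{b1}, with weights $\frac35,\frac25$:
\[
\sum_j|\beta_{j,T}|^{1/2}\lesssim N^{-3/10}T^{-1/50}M^{9/20}.
\]
Summing over dyadic $T$ gives \eqref{goal}. \qed

\section{Global existence and scattering}\label{S4}

In this section we combine the two previous ones.

\begin{lemma}\label{Blem}
There is a bounded real-bilinear map $\B:\X\times\X\to\X$, commuting with spatial translations, such that $\B(u,v)(0)=0$ and
\[
(i\partial_t+\Delta)\B(u,v)=\lambda_1uv+\lambda_2\bar u\bar v
\]
in distributions.
\end{lemma}

\begin{proof}
Suppose first that $u$ and $v$ have finitely many dyadic pieces. Let $F=\lambda_1uv+\lambda_2\bar u\bar v$ and $\B(u,v)=\D F$. Then $F\in L^\infty_t(L^1\cap L^2)$, so $\D F$ is continuous in $\dot H^{-1/2}$. We claim that
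\begin{equation}\label{duality}
\|\D F\|_\X\lesssim\sup\Big|\iint F\bar z\,dx\,dt\Big|,
\end{equation}
where $z$ ranges over functions with $\|z\|_{X^{1/2}}\le1$ that vanish for large $t$.

For the $X^{-1/2}$ norm, test the increments of the profile of $P_N\D F$ over intervals $I_j$ against vectors $g_j$ with $\sum_j\|g_j\|_{L^2}^{p'}\le1$. Since $p'<p$, the function $\sum_j\mathbf 1_{I_j}e^{it\Delta}g_j$ has $V^p$ norm $O(1)$. Duality in $\ell^2_N$ gives the bound.

For the $E$ norm, test $\rho\,\D F$ against $G\in L^2_{t,x}$ with bounded time support. This gives $\iint F\bar z$ with $z=i\int_t^\infty e^{i(t-s)\Delta}\rho G(s)\,ds$. By Lemma \ref{Gamma}, $\|z\|_{X^{1/2}}\lesssim\|G\|_{L^2}$. This proves \eqref{duality}.

Corollary \ref{triX} now gives $\|\B(u,v)\|_\X\lesssim\|u\|_{X^{-1/2}}\|v\|_{X^{-1/2}}$. For general $u\in\X$, the sums $\sum_{2^{-n}\le N\le2^n}P_Nu$ converge to $u$ in $X^{-1/2}$. They also converge in $L^2_{\rm loc}$: use $u\in E$ for the high frequencies and $u\in L^\infty_t\dot H^{-1/2}$ for the low ones. So we can pass to the limit, both in the estimate and in the equation.
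\end{proof}

\begin{proof}[Proof of Theorem \ref{T1}]
A function $u\in\X$ solves \eqref{NLS} if and only if
\[
u=(I-\D L)^{-1}\big(e^{it\Delta}u_0+\B(u,u)\big).
\]
By Proposition \ref{lin} and Lemma \ref{Blem}, the right side is a contraction on a small ball of $\X$. This gives existence, uniqueness, the bound and the Lipschitz dependence. Scattering is \eqref{scat}.

For the last assertion, suppose that the derivatives of $u$ of order at most $|\alpha|<m$ belong to $\X$. Let $v_h$ be a spatial difference quotient of $\partial^\alpha u$, and let $\tau_h$ be the corresponding translation. By the Leibniz rule,
\[
(I-\D L)v_h=\B(u,v_h)+\B(v_h,\tau_hu)+r_h .
\]
Here $r_h$ is bounded in $\X$ uniformly in $h$, by the induction hypothesis, Lemma \ref{Blem}, and \eqref{DL} applied to derivatives and difference quotients of $a$ and $W$. Since $u$ is small, $v_h$ is bounded in $\X$. Letting $h\to0$ completes the induction.
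\end{proof}

\section{The nonlinearity $|u|^2$}\label{S5}

In this section $\lambda_3\neq0$. Multiplying $u$ by a constant, we may assume $\lambda_3=1$. Set
\[
D_R=[0,R^2]\times\{|x|\le R\},\qquad m(R)=\frac1R\iint_{D_R}|u|^2,
\]
and write $m_k=m(2^k)$ and $\Sigma_n=\sum_{0\le k<n}m_k$.

Fix a smooth function $0\le\vartheta\le1$ on $[0,\infty)$, equal to $1$ on $[0,\frac12]$ and vanishing on $[1,\infty)$. Put $\chi_R=\vartheta(t/R^2)^4\vartheta(|x|/R)^4$.

\subsection{A positive solution of the free equation}
For $r\ge1$ and $t\ge0$ define
\[
\Psi_r=\frac1{|x|}\erf\Big(\frac{|x|}{2\sqrt\zeta}\Big),\qquad\zeta=r^2+it,\qquad d_r=r+|x|+\sqrt t .
\]
This is the heat evolution of $1/|x|$ at the complex time $\zeta$. It is smooth, and $(i\partial_t+\Delta)\Psi_r=0$.

\begin{lemma}\label{Psi}
With absolute constants,
\[
\re\Psi_r\sim|\Psi_r|\sim d_r^{-1},\qquad|\nabla\Psi_r|\lesssim d_r^{-1}|\zeta|^{-1/2},\qquad|\nabla\Psi_1(0,x)|\lesssim\jx^{-2}.
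\]
\end{lemma}

\begin{proof}
The number $z=|x|/(2\sqrt\zeta)$ satisfies $|\arg z|\le\pi/4$, so $|e^{-z^2}|\le1$. Therefore
\[
|1-\erf z|=\frac2{\sqrt\pi}\Big|e^{-z^2}\!\int_0^\infty e^{-s^2-2sz}ds\Big|\le\frac2{\sqrt\pi}\int_0^\infty e^{-s^2-\sqrt2\,s|z|}ds\le1-c\min(|z|,1).
\]
Hence $\re\erf z\sim|\erf z|\sim\min(|z|,1)$, which is the first claim. The derivative of $z^{-1}\erf z$ is $O((1+|z|)^{-1})$ in this sector and $O((1+z)^{-2})$ for $z>0$. This gives the other two.
\end{proof}

Let $R\ge2r$. The function $(i\partial_t+\Delta)(\chi_R\Psi_r)$ is supported in $D_R$, in the region where $d_r\sim R$. By Lemma \ref{Psi} it is $O(R^{-2}|\zeta|^{-1/2})$. Since $\int_0^{R^2}|\zeta|^{-1}dt\lesssim\log R$, we get
\begin{equation}\label{err}
\|(i\partial_t+\Delta)(\chi_R\Psi_r)\|_{L^2_{t,x}}^2\lesssim R^{-1}\log R .
\end{equation}
Also, the sum of $2^{-k}$ over the $k\ge0$ with $(t,x)\in D_{2^k}$ is $O(1/d_1)$. Therefore
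\begin{equation}\label{Sn}
\Sigma_n\lesssim\iint\chi_{2^n}\frac{|u|^2}{d_1}.
\end{equation}

\subsection{Failure of scattering}

\begin{proof}[Proof of Theorem \ref{T2}]
Let $u\in\X$ be a solution, and set
\[
w=u-e^{it\Delta}u_0-\D Lu-\B(u,u).
\]
By \eqref{DL} and Lemma \ref{Blem}, $w\in\X$. Moreover $w(0)=0$ and $(i\partial_t+\Delta)w=|u|^2$. Test this equation against $\chi_{2^n}\Psi_1$ and take real parts. By Lemma \ref{Psi}, \eqref{Sn}, \eqref{err} and \eqref{Morrey},
\[
\Sigma_n\lesssim\sqrt n\,\|w\|_E .
\]

Suppose $u_+\ne0$. Choose $g$ with $\hat g\in C_c^\infty(\R^3\setminus\{0\})$ and $\langle u_+,g\rangle\neq0$. For large $K$, nonstationary phase shows that $(1-\vartheta(|x|/Kt))e^{it\Delta}g\to0$ in $H^1$. With \eqref{scat}, this gives $\|u(t)\|_{L^2(|x|\le Kt)}\gtrsim1$ for almost every large $t$. Hence $m(R)\gtrsim1$ for large $R$, and $\Sigma_n\gtrsim n$. This is a contradiction.
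\end{proof}

\subsection{Finite time blow-up}
We now work under the hypotheses of Theorem \ref{T3}. Let $u$ be the $L^2$ solution with data $u_0\in L^2\cap\dot H^{-1/2}$; recall that $L^1\cap L^2\subset\dot H^{-1/2}$. We only consider $R$ with $4R^2<T(u_0)$.

Let $\psi$ be a bounded function that is $C^1$ in time with values in $H^2$ and has compact support in $[0,T(u_0))\times\R^3$. Since $H$ is self-adjoint,
\begin{equation}\label{weak}
\iint_{t\ge t_0}Q(u)\bar\psi=-i\langle u(t_0),\psi(t_0)\rangle+\iint_{t\ge t_0}u\,\overline{(i\partial_t-H)\psi}.
\end{equation}
Let $\Phi$ be the zero energy solution given by Lemma \ref{Phi}. Then
\begin{equation}\label{conj}
(i\partial_t-H)(\Phi\psi)=\Phi(i\partial_t+\Delta)\psi+\mathbf b\cdot\nabla\psi,\qquad\mathbf b=2\nabla\Phi-\Phi a .
\end{equation}
We have $|\mathbf b|\lesssim\jx^{-1-\delta}$, so $\mathbf b\in L^2$. We fix $c_*$ so small that Lemma \ref{Psi} gives
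\[
\re\big(Q(u)\bar\Phi\big)\gtrsim|u|^2,\qquad\re\big(Q(u)\overline{\Phi\Psi_r}\big)\gtrsim|u|^2/d_r .
\]
We will also use Hardy's inequality on the Fourier side, in the form
\begin{equation}\label{Hardy}
\|h\|_{\dot H^{1/2}}\lesssim\||x|^{1/2}\nabla h\|_{L^2}.
\end{equation}

\begin{lemma}\label{apriori}
For $R\ge1$ we have $m(R)\lesssim1+\|u_0\|_{\dot H^{-1/2}}$. For $R\ge2r$,
\begin{equation}\label{main}
\iint\chi_R\frac{|u|^2}{d_r}\lesssim\sqrt{m(R)\log R}+\frac1r+\mathcal I_{r,R}.
\end{equation}
Here $\mathcal I_{r,R}\lesssim\|u_0\|_{L^1}/r$, and also $\mathcal I_{1,R}\lesssim\|u_0\|_{\dot H^{-1/2}}\sqrt{\log R}$.
\end{lemma}

\begin{proof}
Take $t_0=0$ and $\psi=\Phi\chi_{2R}$ in \eqref{weak}. By \eqref{conj}, $|(i\partial_t-H)\psi|\lesssim R^{-2}\chi_{2R}^{1/2}$. By \eqref{Hardy}, $\|\psi(0)\|_{\dot H^{1/2}}\lesssim R$. Therefore
\[
\iint\chi_{2R}|u|^2\lesssim R\|u_0\|_{\dot H^{-1/2}}+R^{1/2}\Big(\iint\chi_{2R}|u|^2\Big)^{1/2},
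\]
which gives the first claim.

Next take $\psi=\Phi\chi_R\Psi_r$, and let $\mathcal I_{r,R}=|\langle u_0,\psi(0)\rangle|$. The two bounds on $\mathcal I_{r,R}$ follow from Lemma \ref{Psi} and \eqref{Hardy}. By \eqref{conj},
\[
(i\partial_t-H)\psi=\Phi(i\partial_t+\Delta)(\chi_R\Psi_r)+\Psi_r\,\mathbf b\cdot\nabla\chi_R+\chi_R\,\mathbf b\cdot\nabla\Psi_r .
\]
The second term is supported in $D_R$ and is $O(R^{-3})$. With \eqref{err}, the first two terms therefore contribute $O(\sqrt{m(R)\log R})$ to \eqref{weak}. For the third we have
\[
\iint d_r|\mathbf b|^2|\nabla\Psi_r|^2\lesssim\|\mathbf b\|_{L^2}^2\int_0^\infty|\zeta|^{-3/2}dt\lesssim\frac1r .
\]
So it contributes at most $Cr^{-1/2}(\iint\chi_R|u|^2/d_r)^{1/2}$. Absorbing this on the left gives \eqref{main}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T3}{\rm(i)}]
Suppose that $u_0\in L^1\cap L^2$ and $T(u_0)=\infty$. By Lemma \ref{apriori} and \eqref{Sn}, the sequence $m_n$ is bounded and $\Sigma_n\lesssim\sqrt{nm_n}+1$. If $\Sigma_n\to\infty$, then $1\le\Sigma_n\lesssim\sqrt{nm_n}$ for all large $n$, which contradicts Lemma \ref{ode}. Hence $\sum m_n<\infty$, and so $\liminf nm_n=0$.

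Let $R=2^n\to\infty$ in \eqref{main}, along a subsequence with $nm_n\to0$. We obtain
\[
\iint\frac{r\,|u|^2}{r+|x|+\sqrt t}\lesssim1+\|u_0\|_{L^1}.
\]
Letting $r\to\infty$ gives $u\in L^2([0,\infty)\times\R^3)$. So there are times $t_n\to\infty$ with $t_n\|u(t_n)\|_{L^2}^2\to0$. For large $n$ we can apply \eqref{LWP} backwards from $t_n$ to $0$. This gives $\|u_0\|_{L^2}\le2\|u(t_n)\|_{L^2}\to0$, so $u_0=0$.
\end{proof}

For part (ii) we need a lower bound on $m(R)$.

\begin{lemma}\label{lower}
Let $u_0=\eps\phi$ with $0\ne\phi\in L^2\cap\dot H^{-1/2}$. If $\eps$ is small and $R\ge\eps^{-8}$, then $m(R)\gtrsim\eps^2$.
\end{lemma}

\begin{proof}
Let $\phi_+$ be as in \eqref{AC}. Choose $g$ with $\hat g\in C_c^\infty(\R^3\setminus\{0\})$ and $\langle\phi_+,g\rangle\neq0$, and let $v=e^{it\Delta}g$. Put $\varrho=1+t+|x|$. By stationary phase, $v$ and $\nabla v$ are $O(\varrho^{-3/2})$, and they are $O(\varrho^{-10})$ unless $|x|\sim t$. Hence $|Lv|\lesssim\varrho^{-5/2-\delta}$.

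Let $t_0=c\eps^{-4}$, with $c\le1$ small depending on $\phi$ and $g$. Since $R\ge t_0^2$, the norm $\|(1-\chi_R)v(t_0)\|_{L^2}$ tends to zero with $\eps$. So \eqref{LWP} and \eqref{AC} give
\[
|\langle u(t_0),\chi_Rv(t_0)\rangle|\gtrsim\eps .
\]

Apply \eqref{weak} with $\psi=\chi_Rv$. We have $(i\partial_t-H)\psi=-\chi_RLv+e$, where $|e|\lesssim R^{-1}(|v|+|\nabla v|)\mathbf 1_{D_R}$. By \eqref{hom}, $\|e\|_{L^2_{t,x}}\lesssim R^{-1/2}$. Thus $e$ contributes $O(\sqrt{m(R)})$.

For dyadic $K\gtrsim t_0$, the set $D_R\cap\{\varrho\sim K\}$ has measure $O(K^4)$ and lies in $D_{\min(R,CK)}$. By Lemma \ref{apriori}, the integral of $|u|^2$ over it is $O(K)$. On this set, therefore,
\[
\iint|u|^2|v|+\iint|u||Lv|\lesssim K^{-1/2}+K^{-\delta}.
\]
Summing over $K$ and using $\delta>1/2$, we find $\eps\lesssim\sqrt{m(R)}+t_0^{-1/2}$. Since $t_0^{-1/2}=O(\eps^2)$, the lemma follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T3}{\rm(ii)}]
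Consider the integers $n$ with $4^{n+1}<T(\eps\phi)$. By Lemma \ref{apriori} and \eqref{Sn},
\[
m_n\lesssim1,\qquad\Sigma_n\lesssim\sqrt{nm_n}+\eps\sqrt n+1 .
\]
By Lemma \ref{lower}, $\Sigma_n\gtrsim\eps^2n$ for $n\ge\eps^{-2}$. Let $n_1=\lceil K\eps^{-2}\rceil$, with $K$ large and independent of $\eps$. For $n\ge n_1$ the terms $\eps\sqrt n+1$ can be absorbed, and we get $1\le\Sigma_n\lesssim\sqrt{nm_n}$. Lemma \ref{ode} shows that $n\lesssim n_1$. Hence $\log T(\eps\phi)\lesssim\eps^{-2}$.
\end{proof}

\subsection{The lower bound on the lifespan}

\begin{proof}[Proof of Theorem \ref{T3}{\rm(iii)}]
Here $H=-\Delta+U$, where $U\in L^{3/2-}\cap L^{3/2+}$, and $H$ has no eigenvalue and no zero resonance. Goldberg \cite{G} proved that then $\|e^{-itH}\|_{L^1\to L^\infty}\lesssim|t|^{-3/2}$. By interpolation,
\begin{equation}\label{disp}
\|e^{-itH}\|_{L^{q,\infty}\to L^{q',\infty}}\lesssim|t|^{3/2-3/q},\qquad1<q<2 .
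\end{equation}
The linear solution $v=\eps e^{-itH}\phi$ is also bounded in $H^1$. So $\|v(t)\|_{L^q}\lesssim\eps\langle t\rangle^{-3/2+3/q}$ for $2\le q\le6$.

Let $\D_H$ be the Duhamel operator of $H$, and let $\|g\|_*=\sup_{0\le t\le T}\langle t\rangle^{1/2}\|g(t)\|_{L^{3,\infty}}$. We claim that
\begin{equation}\label{star}
\|\D_H(g_1g_2)\|_*\lesssim\log(2+T)\|g_1\|_*\|g_2\|_*,\qquad\|\D_H(vg)\|_*\lesssim\eps\|g\|_*,
\end{equation}
and that the same holds when any factor is conjugated.

The first bound follows from \eqref{disp} with $q=3/2$. The same argument proves the second, with no logarithm, if $t\le2$ or if the integration is restricted to $s\ge t/2$.

Let $h_k$ be the contribution of the times $s\le t/2$ with $\langle s\rangle\sim2^k$. Placing $v$ in $L^{12/5}$ or in $L^4$, we get from \eqref{disp}
\[
\|h_k\|_{L^{4,\infty}}\lesssim\eps\|g\|_*\,t^{-1/2}(2^k/t)^{1/4},\qquad
\|h_k\|_{L^{12/5,\infty}}\lesssim\eps\|g\|_*\,t^{-1/2}(2^k/t)^{-1/4}.
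\]
Splitting the sum at an arbitrary index bounds $\sum_kh_k$ by $C\eps\|g\|_*t^{-1/2}$ in the real interpolation space $(L^{4,\infty},L^{12/5,\infty})_{1/2,\infty}=L^{3,\infty}$. This proves \eqref{star}.

By \eqref{star}, the map $w\mapsto\D_HQ(v+w)$ is a contraction on a ball $\|w\|_*\le K\eps^2$, provided that $\eps$ and $\eps^2\log(2+T)$ are small. Finally,
\[
\|Q(u)\|_{L^{5/4}}\lesssim\|u\|_{L^2}^{4/5}\|u\|_{L^{3,\infty}}^{6/5}
\]
is sublinear in $\|u\|_{L^2}$. By the Strichartz estimates, the Picard iterates thus stay bounded in $L^\infty_tL^2_x\cap L^4_tL^3_x$ on $[0,T]$. Their limit is the $L^2$ solution, which therefore exists up to $T=\exp(c\eps^{-2})$.
\end{proof}

\appendix
\section{Technical lemmas}

\begin{lemma}\label{wiener}
Let $I_n$ be finitely many disjoint bounded intervals, and let $\varphi_n=c_0\varphi(c_0\,\cdot)*\mathbf 1_{I_n}$. Let $T\ge1/c_0$, let $\omega$ be a Schwartz function with Fourier support in $[-1,1]$, and write
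\[
\omega((t-t_0)/T)\varphi_n(t)=\int h_n(\mu)e^{i\mu t}d\mu .
\]
Then, for any vectors $x_n$ in a Hilbert space,
\[
\int(|\mu|+T^{-1})\Big\|\sum_nh_n(\mu)x_n\Big\|^2d\mu\lesssim\log T\sum_n\|x_n\|^2 .
\]
\end{lemma}

\begin{proof}
Assume $\sum\|x_n\|^2=1$. The function $x(t)=\sum\mathbf 1_{I_n}(t)x_n$ satisfies $\|x\|_{L^\infty}\le1$ and $\|x(\cdot+h)-x\|_{L^2}^2\le4|h|$. Up to constants, the same bounds hold for $\sum\varphi_nx_n$ and for $\omega((\cdot-t_0)/T)$. So their product $z$ satisfies
\[
\|z(\cdot+h)-z\|_{L^2}^2\lesssim|h|,\qquad\|z\|_{L^2}^2\lesssim T .
\]
By Plancherel's theorem, the region $|\mu|\le1/T$ and each dyadic shell contribute $O(1)$ to the integral. Since the $h_n$ vanish for $|\mu|>2c_0$, there are $O(\log T)$ shells.
\end{proof}

\begin{lemma}\label{Phi}
Under the hypotheses of Theorem \ref{T3} there is $\Phi\in H^2_{\rm loc}$ with
\[
H\Phi=0,\qquad|\Phi|\sim1,\qquad|\arg\Phi|\le c_*,\qquad|\nabla\Phi|\lesssim\jx^{-1-\delta}.
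\]
\end{lemma}

\begin{proof}
We solve $\Phi=1-(-\Delta)^{-1}L\Phi$. If $|F|\le\jx^{-2-\delta}$, then $(-\Delta)^{-1}F$ is $O(\jx^{-\delta})$ and its gradient is $O(\jx^{-1-\delta})$. For small $C_0$ the equation is therefore a contraction for the norm $\|\Phi\|_{L^\infty}+\|\jx^{1+\delta}\nabla\Phi\|_{L^\infty}$, and $\Phi$ is uniformly close to $1$.

Now let $A=0$. The operator $(-\Delta)^{-1}U$ is compact on the continuous functions vanishing at infinity. If $h=-(-\Delta)^{-1}Uh$, then $h=O(\jx^{-\delta})$, and a second iteration gives $h=O(\jx^{-1})$. So $h=0$ by (B). The Fredholm alternative provides a real solution $\Phi$ tending to $1$ at infinity, with the stated gradient bound.

Its negative part $\Phi_-$ has compact support and $\langle H\Phi_-,\Phi_-\rangle=0$. Since $H\ge0$, this forces $H\Phi_-=0$, so $\Phi_-=0$ by (B). Harnack's inequality then gives $\inf\Phi>0$.
\end{proof}

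\begin{lemma}\label{ode}
Let $m_k\ge0$ and $\Sigma_n=\sum_{k<n}m_k$. Suppose that $m_n\le C_1$ and $1\le\Sigma_n\le C_1\sqrt{nm_n}$ for $n_1\le n\le n_2$. Then $n_2\le C_2n_1$, where $C_2$ depends only on $C_1$.
\end{lemma}

\begin{proof}
In this range $\Sigma_{n+1}\le(1+C_1)\Sigma_n$, so
\[
\frac1{\Sigma_n}-\frac1{\Sigma_{n+1}}=\frac{m_n}{\Sigma_n\Sigma_{n+1}}\ge\frac1{C_1^2(1+C_1)\,n}.
\]
Summing over $n$ gives $\log(n_2/n_1)\le C_1^2(1+C_1)$.
\end{proof}

\end{document}
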